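\documentclass[reqno,10pt]{amsart}
\usepackage[top=2.2cm,bottom=2.2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\d{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}
\title[From Boltzmann-Fermi-Dirac to Leray solutions]{The Incompressible Navier-Stokes-Fourier Limit from Weak Solutions of the Boltzmann-Fermi-Dirac Equation}
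\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann-Fermi-Dirac equation in $\R^3$ for hard spheres and for hard and soft potentials, with or without angular cutoff. We construct global weak solutions for all data of finite relative entropy. In the incompressible Navier-Stokes scaling, we prove that the fluctuations of any weak solutions with bounded scaled entropy converge strongly, along subsequences and for all time, to a weak solution of the Navier-Stokes-Fourier equations. The data need not be small, regular or well prepared. If the initial fluctuations converge strongly, the limit is a Leray solution, even in the presence of acoustic waves and an initial layer.

\smallskip
\noindent\textsc{Keywords.} Boltzmann-Fermi-Dirac equation, Weak solutions, Navier-Stokes-Fourier limit, Leray solutions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

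\subsection{The Boltzmann-Fermi-Dirac equation}
A dilute gas of fermions is described by a density $F(t,x,v)$, $x,v\in\R^3$, which obeys the Pauli bound $0\le F\le1$ and solves
\[
\partial_tF+v\cdot\nabla_xF=C(F),\qquad C(F)=\iint_{\R^3\times\mathbb S^2}b(r,\vartheta)\,(\Gamma^+-\Gamma^-)\,\d\sigma\,\d v_1 .
\]
Here
\[
\Gamma^+=F'F_1'(1-F)(1-F_1),\qquad \Gamma^-=FF_1(1-F')(1-F_1'),
\]
where $F_1,F',F_1'$ are the values of $F$ at $v_1,v',v_1'$, and
\[
r=|v-v_1|,\quad v'=\frac{v+v_1+r\sigma}2,\quad v_1'=\frac{v+v_1-r\sigma}2,\quad \cos\vartheta=\frac{v-v_1}{r}\cdot\sigma .
\]
By symmetry we may take $b=0$ for $\vartheta>\pi/2$. For $r>0$ and a.e. $\vartheta\in(0,\pi/2)$ we assume:
\begin{itemize}
\item[(H1)] $0<b(r,\vartheta)\le r^\gamma b_0(\vartheta)$, where $\int_0^{\pi/2}b_0(\vartheta)\vartheta^{2s}\sin\vartheta\,\d\vartheta<\infty$ for some $s\in[0,1]$ with $-3<\gamma+2s<2$;
\item[(H2)] $C^{-1}b(r,\vartheta)\le b(\tilde r,\vartheta)\le Cb(r,\vartheta)$ whenever $r\le\tilde r\le2r$.
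\end{itemize}
These conditions hold for hard spheres, for all kernels $r^\gamma b_0(\vartheta)$ with $-3<\gamma\le1$ and $b_0>0$ satisfying Grad's cutoff, and for all inverse power laws without cutoff except the Coulomb law. They also hold for the weak-coupling kernels $r\big(\hat\phi(r\sin\frac\vartheta2)-\hat\phi(r\cos\frac\vartheta2)\big)^2$ when $\phi$ is a screened Coulomb potential or $\phi=|x|^{-\beta}$, $1<\beta<3$.

We fix any $\alpha\in\R$ and consider the global Fermi-Dirac distribution
\[
\mu(v)=\frac1{1+e^{|v|^2/2-\alpha}},\qquad m=\mu(1-\mu).
\]
For $F=\mu$, both $\Gamma^+$ and $\Gamma^-$ equal $\cN=(mm_1m'm_1')^{1/2}$. With Knudsen number $\e\in(0,1)$, the incompressible Navier-Stokes scaling is
\begin{equation}\label{BFD}
\partial_tF_\e+\frac1\e v\cdot\nabla_xF_\e=\frac1{\e^2}C(F_\e),\qquad F_\e|_{t=0}=F_\e^\inn,\qquad F_\e=\mu+\e f_\e .
\end{equation}

Let $\cC=\{(v,v_1,\sigma):\vartheta\le\pi/2\}$, with the measure $\d\sigma\,\d v_1\d v$. Write $[\psi]=\psi'+\psi_1'-\psi-\psi_1$ and $\Phi=\sqrt{\Gamma^+}-\sqrt{\Gamma^-}$. The local relative entropy, the local dissipation and the weak form of the collision operator are
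\begin{gather*}
H(F)=\int_{\R^3}h\,\d v,\qquad h=F\log\frac F\mu+(1-F)\log\frac{1-F}{1-\mu},\\
D(F)=\int_\cC b\,\Phi^2,\qquad C(F;\psi)=-\frac14\int_\cC b\,(\Gamma^+-\Gamma^-)[\psi].
\end{gather*}

\begin{definition}
A \emph{weak solution} of \eqref{BFD} is a function $0\le F\le1$, weak-$\star$ continuous from $[0,\infty)$ to $L^\infty(\R^6)$, with $F(0)=F^\inn$, such that
\begin{equation}\label{ent}
\int H(F(t))\,\d x+\frac1{\e^2}\int_0^t\!\!\int D(F)\,\d x\,\d t'\le\int H(F^\inn)\,\d x<\infty\qquad(t\ge0),
\end{equation}
and which satisfies \eqref{BFD} against test functions $\psi\in C_c^\infty([0,\infty)\times\R^6)$, with $\int C(F)\psi\,\d v$ read as $C(F;\psi)$.
\end{definition}

Lemma \ref{lem:coll} shows that $C(F;\psi)$ is well defined. Since $\Phi^2\le\frac14(\Gamma^+-\Gamma^-)\log(\Gamma^+/\Gamma^-)$, the usual entropy inequality implies \eqref{ent}.

\subsection{Well-posedness and hydrodynamic limits}
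Global solutions for large data were constructed by Dolbeault \cite{Do} for integrable kernels and by Lions \cite{Li} for a class of locally integrable kernels. Alexandre \cite{Al} and Lu \cite{Lu} treated certain singular kernels.

The fluid limits were derived formally by Zakrevskiy \cite{Za}. Jiang, Xiong and Zhou \cite{JXZ} proved the Navier-Stokes-Fourier limit for hard spheres and data small in $H^N_xL^2_v$, $N\ge4$. Jiang, Wang and Zhou \cite{JWZ} then treated cutoff hard potentials and well-prepared fluid data of any size in $H^{1/2}$, on the life span of the strong fluid solution. For the underlying spectral method see \cite{CGT,GeL}. All these results require a strong solution of the fluid equations.

For the classical Boltzmann equation, the program of Bardos, Golse and Levermore \cite{BGL} removes this restriction by passing from renormalized solutions to Leray solutions \cite{Le}. It was completed by Golse and Saint-Raymond \cite{GS1,GS2}, and extended to soft potentials by Levermore and Masmoudi \cite{LM} and to long-range interactions by Ars\'enio \cite{Ar}. For fermions, Allemand \cite{All} obtained the incompressible Euler limit under an additional hypothesis on large velocities. The closest work to ours is that of Sampaio \cite{Sa}, who derived the acoustic and Stokes-Fourier systems from weak solutions on the torus, for $b\le C(1+r)$. Both systems are linear, and the Stokes limit requires the Mach number to be much smaller than the Knudsen number. To our knowledge, the Navier-Stokes limit of weak solutions has not been proved for any kernel. We prove it for all kernels satisfying (H1)--(H2).

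\medskip\noindent{\bf Notation.}
We write $\jv=(1+|v|^2)^{1/2}$ and $\langle\varphi,\psi\rangle=\int\varphi\psi\,m\,\d v$. The norm $\|\cdot\|$ is that of $L^2(\d x)$, or of $L^2(m\,\d v\,\d x)$ for functions of $(x,v)$. The linearized operator $L$ is defined by the form
\[
\cE(\varphi,\psi)=\frac14\int_\cC b\,\cN[\varphi][\psi],\qquad \cE(\varphi)=\cE(\varphi,\bar\varphi).
\]
Put $\xi=(1,v,|v|^2/2)$. A measurable function with $[\varphi]=0$ a.e. lies in the span of the components of $\xi$ \cite[Section 3.1]{CIP}. We call this span $Null(L)$ and denote by $\mathbf P$ the orthogonal projection onto it. The Leray projection is $\mathcal P$. We use the constants
\[
E_2=\tfrac13\langle|v|^2,1\rangle,\qquad K_A=\frac{\langle|v|^4,1\rangle}{2\langle|v|^2,1\rangle},\qquad C_A=\big\langle\tfrac{|v|^2}2-K_A,\tfrac{|v|^2}2-K_A\big\rangle,
\]
which agree with those of \cite{JXZ}. The components of
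\[
A=\big(\tfrac{|v|^2}2-K_A\big)v,\qquad B=v\otimes v-\tfrac{|v|^2}3I
\]
are orthogonal to $Null(L)$. We fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and set $\chi_R=\chi(\cdot/R)$. Finally, $k=\max(\gamma+2s,0)<2$.

\subsection{Main results}
We assume (H1)--(H2) throughout. The first theorem provides the solutions. It overlaps with \cite{Al,Do,Li,Lu}, but we need it for our kernels, for infinite total mass, and with the bound \eqref{ent}.

\begin{theorem}\label{th1}
Let $0<\e<1$, $0\le F^\inn\le1$ and $\int H(F^\inn)\,\d x<\infty$. Then \eqref{BFD} has a global weak solution.
\end{theorem}

The second theorem concerns the limit to
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&E_2(\partial_tu+u\cdot\nabla_xu)+\nabla_xp=\nu_*\Delta_xu,\qquad\nabla_x\cdot u=0,\\
&C_A(\partial_t\theta+u\cdot\nabla_x\theta)=\kappa_*\Delta_x\theta .
\end{aligned}\right.
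\end{equation}
The coefficients $\nu_*=\langle B_{12},L^{-1}B_{12}\rangle>0$ and $\kappa_*=\langle A_1,L^{-1}A_1\rangle>0$ are defined in Section \ref{sec:L}.

\begin{theorem}\label{th2}
Let $F_\e$ be any weak solutions of \eqref{BFD} with $\int H(F_\e^\inn)\,\d x\le C_0\e^2$. Suppose that $f_\e(0)\wto mg^\inn$ weakly in $L^2(\R^6)$, which always holds along a subsequence. Set
\[
u^\inn=\frac{\mathcal P\langle v,g^\inn\rangle}{E_2},\quad
\theta^\inn=\frac{\langle\frac{|v|^2}2-K_A,g^\inn\rangle}{C_A},\quad
\mathfrak d=\limsup_{\e\to0}\frac1{\e^2}\int H(F_\e^\inn)\,\d x-\frac12\|g^\inn\|^2\ge0 .
\]
Then every sequence $\e\to0$ has a subsequence along which
\begin{equation}\label{conv}
f_\e\to m\Big(u\cdot v+\theta\big(\tfrac{|v|^2}2-K_A\big)\Big)
\end{equation}
strongly in $L^2_\loc([0,\infty)\times\R^3;L^2(\d v))$ and in $L^1_\loc([0,\infty)\times\R^3;L^1(\jv^2\d v))$. The pair $(u,\theta)\in C_w([0,\infty);L^2)\cap L^2(0,\infty;\dot H^1)$ is a weak solution of \eqref{NSF} with data $(u^\inn,\theta^\inn)$. For all $t\ge0$,
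\begin{align}
\frac{E_2}2\|u(t)\|^2+\nu_*\int_0^t\|\nabla_xu\|^2\d t'&\le\frac{E_2}2\|u^\inn\|^2+\mathfrak d,\label{Leray}\\
\frac{C_A}2\|\theta(t)\|^2+\kappa_*\int_0^t\|\nabla_x\theta\|^2\d t'&=\frac{C_A}2\|\theta^\inn\|^2.\label{temp}
\end{align}
If $f_\e(0)/m\to g^\inn$ strongly in $L^2(m\,\d v\,\d x)$, then $\mathfrak d=0$, so that $u$ is a Leray solution.
\end{theorem}

Every $g^\inn\in L^2(m\,\d v\,\d x)$ is reached with $\mathfrak d=0$: take $f_\e(0)=mg^\inn\one_{\e|g^\inn|\le1}$. Note that the acoustic and microscopic parts of $g^\inn$ do not appear in \eqref{Leray}. Thus, when $\mathfrak d=0$, the whole family converges on any time interval on which the Leray solution is unique, also for ill-prepared data. We do not prove uniqueness or regularity of $F_\e$, nor a rate of convergence. Our constants depend on $\alpha$.

The overall scheme, with approximate conservation laws and a cutoff at large velocities, is that of \cite{BGL,GoL,GS2}. The difference is that we do not renormalize the kinetic equation. We use the Pauli bound in three ways instead. It bounds the collision term by a linear functional of $F$ (Lemma \ref{lem:coll}). It carries a relaxation estimate from bounded velocities to all velocities (Lemma \ref{lem:tail}). Finally, it turns velocity averaging into a uniform $L^{19/9}$ bound (Lemma \ref{lem:av}). Because $19/9>2$, the set where $F_\e$ is far from equilibrium has measure much smaller than $\e^2$ and can be discarded.

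Section \ref{sec2} contains estimates in the variable $v$ alone. Theorem \ref{th1} is proved in Section \ref{sec3} and Theorem \ref{th2} in Section \ref{sec4}.

\section{Some basic estimates}\label{sec2}

In this section $F$ is a measurable function of $v$ with values in $[0,1]$. We write $v^1,\dots,v^4$ for $v,v_1,v',v_1'$.

The \emph{collision symmetries} $(v,v_1,\sigma)\mapsto(v_1,v,-\sigma)$ and $(v,v_1,\sigma)\mapsto(v',v_1',(v-v_1)/r)$ preserve $r$, $\vartheta$ and the measure. We have $|v-v'|=r\sin\frac\vartheta2$ and $|v-v_1'|=r\cos\frac\vartheta2$. Rotation invariance and scaling then give, for fixed $v$ and $\beta,\varphi\ge0$, the changes of variables of \cite{ADVW}:
\begin{equation}\label{cv}
\iint\beta(\vartheta)\varphi(v')\,\d\sigma\d v_1=\int\frac{\beta\,\d\sigma}{\sin^3\frac\vartheta2}\int\varphi,\qquad
\iint\beta(\vartheta)\varphi(v_1')\,\d\sigma\d v_1=\int\frac{\beta\,\d\sigma}{\cos^3\frac\vartheta2}\int\varphi .
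\end{equation}
Together with the symmetries, this yields the \emph{pair property}: on $\cC\cap\{\vartheta\ge\vartheta_0\}$, $\vartheta_0>0$, the image of the measure under any pair $(v^i,v^{i'})$, $i\ne i'$, is a constant multiple of Lebesgue measure on $\R^6$.

The sets
\[
\cK_j=\cC\cap\{|v|^2+|v_1|^2\le j^2,\ \vartheta\ge1/j,\ 1/j\le b\le j\}
\]
are invariant under the symmetries and exhaust $\cC$ up to a null set. By (H1)--(H2) there are $\vartheta_0>0$, a set $\Theta\subset[\vartheta_0,\pi/2]$ of positive measure and $N_0\ge4$ such that
\begin{equation}\label{lower}
C^{-1}r^{-N_0}\le b(r,\vartheta)\le Cr^{N_0}\qquad(r\ge1,\ \vartheta\in\Theta).
\end{equation}

\subsection{Estimates for the entropy and the collision operator}
Let $M(v)=e^{\alpha+2-|v|^2/4}$.

\begin{lemma}\label{lem:ent}
We have
\begin{gather}
(\sqrt F-\sqrt\mu)^2+(\sqrt{1-F}-\sqrt{1-\mu})^2\le h,\qquad \frac{(F-\mu)^2}{2(m+|F-\mu|)}\le h\le\frac{(F-\mu)^2}m,\label{h1}\\
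\jv^2F\le4h\ \text{ if }F>M,\qquad |F-\mu|\le2\sqrt{Mh}\ \text{ if }F\le M.\label{h2}
\end{gather}
In particular, $\jv^2(F-\mu)^2\lesssim h$ and $\int\jv^2F\,\d v\lesssim1+H(F)$.
\end{lemma}

\begin{proof}
Let $h_0(z)=z\log z-z+1\ge(\sqrt z-1)^2$. Then $h=\mu h_0(F/\mu)+(1-\mu)h_0\big(\frac{1-F}{1-\mu}\big)$, which gives the first bound. The other two bounds in \eqref{h1} follow from $\partial_F^2h=1/(F(1-F))$ and from $\log z\le z-1$. If $F>M$, then $h\ge F(\log(F/\mu)-1)\ge F(1+|v|^2/4)$. If $F\le M$, then $|F-\mu|\le(\sqrt F+\sqrt\mu)\sqrt h\le2\sqrt{Mh}$.
\end{proof}

\begin{lemma}\label{lem:coll}
Let $R\ge1$ and $\psi\in C^1_c(B_R)$. Then
\begin{equation}\label{c1}
|C(F;\psi)|\lesssim R^{5/2}\|\psi\|_{C^1}\sqrt{D(F)}\,\Big(\int\jv^kF\,\d v\Big)^{1/2}.
\end{equation}
If $\psi$ agrees on $B_{R/2}$ with an element of $Null(L)$, the last integral may be restricted to $|v|\ge R/4$. For each fixed $\psi$ there are numbers $\delta_j\to0$ and $C_j$, independent of $F$, such that
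\begin{gather}
\int_{\cC\setminus\cK_j}b\,(\Gamma^++\Gamma^-)[\psi]^2\le\delta_j\,(1+H(F)),\label{c2}\\
\Big|C(F;\psi)+\frac12\int_\cC b\sqrt\cN\,\Phi[\psi]\Big|\le\sqrt{D(F)}\,\big(C_j\sqrt{H(F)}+C\sqrt{\delta_j}\big).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
As for the $H$-solutions of \cite{Vi}, write $\Gamma^+-\Gamma^-=\Phi(\sqrt{\Gamma^+}+\sqrt{\Gamma^-})$ and apply the Cauchy-Schwarz inequality. By the symmetries and the Pauli bound $\Gamma^-\le\min(F,F_1)$,
\[
\int_\cC b\,(\Gamma^++\Gamma^-)[\psi]^2\le4\int FW\,\d v,\qquad W(v)=\iint_{|v_1|\le|v|}b\,[\psi]^2\,\d\sigma\d v_1 .
\]
We claim that $W\lesssim R^5\|\psi\|_{C^1}^2\jv^k$. Normalize $\|\psi\|_{C^1}=1$. Then $|[\psi]|\lesssim\min(1,\vartheta r)\le(\vartheta r)^s$, so
\[
b[\psi]^2\lesssim r^{\gamma+2s}b_0(\vartheta)\vartheta^{2s}.
\]
For $|v|\le4R$ this gives $W\lesssim R^{3+\gamma+2s}\le R^5$. Let $|v|>4R$. If $[\psi]\ne0$, one of $v_1,v',v_1'$ lies in $B_R$, and hence $\frac34|v|\le r\le2|v|$. If $v'\in B_R$, then moreover $\sin\frac\vartheta2\ge\frac38$. So \eqref{cv} gives $W\lesssim R^3|v|^{\gamma+2s}$. This proves the claim and \eqref{c1}. If $\psi$ is a collision invariant on $B_{R/2}$, then $W=0$ on $B_{R/4}$ by conservation of energy.

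Define $W_j$ like $W$, with the integral restricted to $\cC\setminus\cK_j$. Then $W_j\downarrow0$ a.e., and
\[
\int FW_j\,\d v\le\int_{B_\rho}W_j\,\d v+C\rho^{k-2}(1+H(F)).
\]
Letting $\rho$ tend slowly to infinity with $j$ gives \eqref{c2}.

The left side of \eqref{c3} is $\frac14|\int b\,\Phi(\sqrt{\Gamma^+}+\sqrt{\Gamma^-}-2\sqrt\cN)[\psi]|$. On $\cK_j$ we use $|\sqrt{\Gamma^\pm}-\sqrt\cN|\le\sum_i\sqrt{h(v^i)}$, which follows from \eqref{h1}. On $\cC\setminus\cK_j$ we use \eqref{c2} for $F$ and for $\mu$.
\end{proof}

\subsection{Weak limits in the collision operator}
The next lemma is in the spirit of the compactness of the gain term in \cite{Li}.

\begin{lemma}\label{lem:three}
Let three sequences converge weak-$\star$ in $L^\infty(\R^3)$, and evaluate them at three distinct velocities among $v^1,\dots,v^4$. Then their product converges weak-$\star$ in $L^\infty(\cC)$ to the product of the limits.
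\end{lemma}

\begin{proof}
By the symmetries we may consider $\beta_n(v)\varphi_n(v')\psi_n(v_1')$, and we work with all $\sigma\in\mathbb S^2$. Put $v'=v+\rho\omega$ and $v_1'=v+\rho_1\omega_1$ with $\omega,\omega_1\in\mathbb S^2$. In these Carleman coordinates $r\,\d\sigma\d v_1$ is a constant multiple of $\rho\rho_1\delta(\omega\cdot\omega_1)\,\d\rho\,\d\rho_1\d\omega\,\d\omega_1$. By density it suffices to test against $r\,\zeta_0(v)\zeta(\rho\omega)\zeta_1(\rho_1\omega_1)$ with $\zeta_0,\zeta,\zeta_1\in C_c(\R^3)$.

For fixed $v$, the functions $\omega\mapsto\int_0^\infty\zeta(\rho\omega)\varphi_n(v+\rho\omega)\rho\,\d\rho$ are bounded and converge weakly in $L^2(\mathbb S^2)$. The same holds for $\psi_n$. They are paired through the kernel $\delta(\omega\cdot\omega_1)$ of the Funk transform. This operator is compact on $L^2(\mathbb S^2)$, since its eigenvalue on spherical harmonics of degree $l$ is $2\pi P_l(0)\to0$, where $P_l$ is the Legendre polynomial. Thus the pairing converges boundedly for every $v$. It remains to integrate it against $\zeta_0\beta_n$.
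\end{proof}

The lemma does not cover products of four factors. These cancel in $\Gamma^+-\Gamma^-$, but they occur in $\Phi^2$.

\begin{lemma}\label{lem:weak}
Let $0\le F_n\le1$ and $F_n\wto F$ weak-$\star$ in $L^\infty(\R^3)$.
\begin{itemize}
\item[(i)] $\Gamma_n^+-\Gamma_n^-\wto\Gamma^+-\Gamma^-$ weak-$\star$, and $\int_{\cK_j}b\,\Phi^2\le\liminf\int_{\cK_j}b\,\Phi_n^2$ for every $j$.
\item[(ii)] If $F=\mu$ and $D(F_n)\to0$, then $F_n\to\mu$ in $L^2_\loc$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $d_n=F_n-F$. We write $\prod$ for the product of the values at the four velocities, and we pass to subsequences freely.

(i) The first assertion follows from Lemma \ref{lem:three}. Let $s_n=\sqrt{F_n(1-F_n)}$. The function
\[
w_n=s_n^2+d_n^2=F(1-F)+(1-2F)d_n
\]
converges weak-$\star$ to $w=F(1-F)$. By the Cauchy-Schwarz inequality, $\prod s_n-\prod d_n\le\prod\sqrt{w_n}$. Hence, for every constant $\tau>0$,
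\[
\Phi_n^2=\Gamma_n^++\Gamma_n^--2\prod s_n\ge\Big(\Gamma_n^++\Gamma_n^--2\prod d_n\Big)-\tau\,w_n(v)w_n(v_1)-\tau^{-1}w_n(v')w_n(v_1').
\]
The bracket contains no product of four factors $d_n$. By Lemma \ref{lem:three}, any weak-$\star$ limit of $\Phi_n^2$ is at least $\Gamma^++\Gamma^--\tau ww_1-\tau^{-1}w'w_1'$ a.e. The supremum of this expression over rational $\tau$ is $\Phi^2$.

(ii) Let $d_n^2\wto V$ in $L^\infty(\R^3)$ and $\prod d_n\wto Z$ in $L^\infty(\cC)$. Write $\Gamma^+=(1-F)P^+$ and $\Gamma^-=FP^-$, where $P^\pm$ do not involve $F(v)$. Then
\[
d_n(v)(\Gamma_n^+-\Gamma_n^-)=d_n(v)\big((1-\mu)P_n^+-\mu P_n^-\big)-d_n(v)^2(P_n^++P_n^-).
\]
The left side tends to zero in measure on each $\cK_j$. The cubic part of $P_n^\pm$ is $\mp d_n(v_1)d_n(v')d_n(v_1')$. So $P_n^++P_n^-$ has degree two in $d_n$, and its value at $\mu$ is $\cN/m$. Lemma \ref{lem:three} gives $0=-Z-V(v)\cN/m(v)$. It also gives $0\le\lim\prod F_n=\prod\mu+Z$. Therefore
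\[
V(v)\le m(v)\,\cN^{-1}\prod\mu=m(v)\,e^{2\alpha-(|v|^2+|v_1|^2)/2}\qquad\text{for a.e. }(v,v_1).
\]
Letting $|v_1|\to\infty$ shows that $V=0$.
\end{proof}

\subsection{Relaxation to local equilibria}
For $\lambda\in\R^5$ with $|\lambda|\le\frac14$, let
\[
\mu_\lambda=\big(1+e^{|v|^2/2-\alpha-\lambda\cdot\xi}\big)^{-1},
\]
and define $m_\lambda$ and $\cN_\lambda$ accordingly. Since $|\xi|=1+|v|^2/2$, we have $\mu_\lambda\le e^{\alpha+1/4-3|v|^2/8}\le M/2$. Write $F=\sin^2a$ and $\mu_\lambda=\sin^2a_\lambda$ with angles in $[0,\pi/2]$. We measure the distance from $F$ to $\mu_\lambda$ by
\[
y=\sin(a-a_\lambda),\qquad\text{with the norms}\quad |y|_N^2=\int\jv^{-N}y^2\,\d v .
\]
In these variables
\[
\Phi=\sin a'\sin a_1'\cos a\cos a_1-\sin a\sin a_1\cos a'\cos a_1'.
\]
This expression vanishes at $a_\lambda$. Its partial derivatives there are $\pm\sqrt{\cN_\lambda/m_\lambda(v^i)}$, with the plus sign for the primed velocities. Insert the addition formulas for $a=a_\lambda+(a-a_\lambda)$ and use $0\le1-\cos(a-a_\lambda)\le y^2$. This gives
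\begin{gather}
F\le M+2y^2,\qquad |F-\mu_\lambda-2\sqrt{m_\lambda}\,y|\le2y^2,\label{Fy}\\
\Phi=\sqrt{\cN_\lambda}\,\Big[\frac y{\sqrt{m_\lambda}}\Big]+O\Big(\sum_{i\ne i'}|y(v^i)y(v^{i'})|\Big).\label{Phiy}
\end{gather}
For $\lambda=0$ we have $y^2\le h$ by \eqref{h1}, and consequently
\begin{equation}\label{Phi0}
\int_{\cK_j}\Big|\Phi-\frac12\sqrt\cN\Big[\frac{F-\mu}m\Big]\Big|\le C_jH(F).
\end{equation}

\begin{lemma}\label{lem:tail}
There are $N\ge4$ and $\rho_0$ such that, for all $F$ and all $|\lambda|\le\frac14$,
\[
|y|_N^2\lesssim D(F)+\int_{B_{\rho_0}}y^2\,\d v .
\]
\end{lemma}

\begin{proof}
Replace $a_1,a',a_1'$ in $\Phi$ by their equilibrium values. The result is
\[
-y(v)\,\frac{\sin a_\lambda(v_1)\cos a_\lambda(v')\cos a_\lambda(v_1')}{\cos a_\lambda(v)}.
\]
For $|v_1|\le1$ the fraction is bounded below. Since $\Phi$ is Lipschitz in the angles,
\begin{equation}\label{point}
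y(v)^2\lesssim\Phi^2+y(v_1)^2+y(v')^2+y(v_1')^2\qquad(|v_1|\le1).
\end{equation}
For $\vartheta\in\Theta$, both $|v'-v_1|$ and $|v_1'-v_1|$ are at most $r\cos\frac{\vartheta_0}2$. So there are $\rho_0\ge2$ and $\tau<1$ such that $\langle v'\rangle,\langle v_1'\rangle\le\tau\jv$ whenever $|v|\ge\rho_0$, $|v_1|\le1$ and $\vartheta\in\Theta$. Multiply \eqref{point} by $\jv^{-N}$, $N\ge N_0$, and integrate over these collisions. By \eqref{lower} and the pair property for $(v_1,v')$ and $(v_1,v_1')$,
\[
\int_{|v|\ge\rho_0}\jv^{-N}y^2\,\d v\le CD(F)+C\int_{B_1}y^2\,\d v+C\tau^N|y|_N^2,
\]
with $C$ independent of $N$. The norm $|y|_N$ is finite because $|y|\le1$. Choose $N$ with $C\tau^N\le\frac12$.
\end{proof}

This $N$ is fixed from now on. Let $(\psi_i)_{i\ge1}\subset C_c^\infty(\R^3)$ be dense in $L^1$, with $(\psi_1,\dots,\psi_5)=\chi\xi$. The matrix $\Sigma=\int\chi\,\xi\otimes\xi\,m\,\d v$ is invertible. By the inverse function theorem, if $\varrho=\int(F-\mu)\chi\xi\,\d v$ is small, there is a unique small $\lambda$, depending smoothly on $\varrho$, such that
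\begin{equation}\label{lambda}
\int(F-\mu_\lambda)\chi\xi\,\d v=0,\qquad\lambda=\Sigma^{-1}\varrho+O(|\varrho|^2).
\end{equation}

\begin{proposition}\label{prop:relax}
There is an integer $J\ge5$ with the following property. If
\begin{equation}\label{good}
D(F)\le\frac1J\qquad\text{and}\qquad\Big|\int(F-\mu)\psi_i\,\d v\Big|\le\frac1J\quad(1\le i\le J),
\end{equation}
then \eqref{lambda} defines $\lambda$ with $|\lambda|\le\frac14$, and $|y|_N^2\le JD(F)$.
\end{proposition}

\begin{proof}
Suppose not. Then for all large $n$ there is $F_n$ satisfying \eqref{good} with $J=n$ and with $\tau_n^2:=|y_n|_N^2>nD(F_n)$. We have $F_n\wto\mu$, $\lambda_n\to0$ and $D(F_n)\to0$. Lemma \ref{lem:weak}(ii) and dominated convergence give $\tau_n\to0$.

The functions $Z_n=y_n/(\tau_n\sqrt{m_{\lambda_n}})$ are bounded in $L^2_\loc$. Let $Z$ be a weak limit. By the pair property, the remainder in \eqref{Phiy} is $O(\tau_n^2)$ in $L^2(\cK_j)$. Also $\Phi_n=o(\tau_n)$ in that space. Hence $[Z_n]\to0$ in $L^2(\cK_j)$ for every $j$. It follows that $[Z]=0$ a.e. on $\cC$, and then for a.e. $\sigma\in\mathbb S^2$, since $[Z]$ is even in $\sigma$. So $Z\in Null(L)$. Dividing the first identity of \eqref{lambda} by $\tau_n$ and using \eqref{Fy}, we find $\langle\chi\xi,Z\rangle=0$. Thus $Z=0$.

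For $i\ne1$, the integral $\int_{\cK_j}Z_n(v)Z_n(v^i)$ is a quadratic form with a bounded, compactly supported kernel on $\R^6$. It therefore tends to zero. Since $\int_{\cK_j}Z_n(v)[Z_n]\to0$, we obtain $\int_{\cK_j}Z_n(v)^2\to0$. For large $j$, the set $\cK_j$ contains all collisions with $|v|\le\rho_0$, $1\le r\le2$ and $\vartheta\in\Theta$. So $Z_n\to0$ in $L^2(B_{\rho_0})$. Lemma \ref{lem:tail} now gives $\tau_n^2=o(\tau_n^2)$, a contradiction.
\end{proof}

\subsection{Properties of the linear operator $L$}\label{sec:L}
For $l\in\{0,N\}$, let $\cH_l$ be the Hilbert space of all $\varphi$ for which the squared norm $|\sqrt m\,\varphi|_l^2+\cE(\varphi)$ is finite.

\begin{proposition}\label{prop:L}
The space $C_c^\infty(\R^3)$ is dense in $\cH_0$ and in $\cH_N$. Moreover,
\begin{equation}\label{coer}
\inf_{\ell\in\R^5}|\sqrt m\,(\varphi-\ell\cdot\xi)|_N^2\lesssim\cE(\varphi)\qquad(\varphi\in\cH_N).
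\end{equation}
\end{proposition}

\begin{proof}
Note that $m\approx e^{-|v|^2/2}$ and $\cN\approx e^{-(|v|^2+|v_1|^2)/2}$. Suppose that $|\psi|+|\nabla\psi|\le\delta e^{\tau'|v|^2/4}$ with $0<\tau'<1$. Then $|[\psi]|\lesssim\delta(\vartheta r)^se^{\tau'(|v|^2+|v_1|^2)/4}$, so (H1) gives
\begin{equation}\label{growth}
\|\psi\|_{\cH_l}\le C_{\tau'}\delta .
\end{equation}

For $\frac12<\tau<1$ and $|w|\le1$, let $T_wv=\tau v+(1-\tau)w$. This map sends collisions to collisions with the same $\sigma$ and $\vartheta$, and it multiplies $r$ by $\tau$. It also satisfies $|T_wv|^2\le\tau|v|^2+1$. By (H2), composition with $T_w$ is uniformly bounded on $L^2(\cC;b\cN)$. It is also uniformly bounded on $L^2(\jv^{-l}m\,\d v)$. On both spaces it converges strongly to the identity as $\tau\to1$, uniformly in $w$. Indeed, this is clear for continuous functions of compact support (contained in $\{r>0,\vartheta>0\}$ in the first case), and these are dense.

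Let $\varphi\in\cH_l$, and let $\varphi_\tau$ be the average of $\varphi\circ T_w$ with weight $\chi(w)$. Then $\varphi_\tau\to\varphi$ in $\cH_l$. The function $\varphi_\tau$ is smooth, and
\[
|\varphi_\tau(v)|+|\nabla\varphi_\tau(v)|\le C_\tau\|\varphi\|_{L^2(B(\tau v,1-\tau))}\le C_{\tau,\varphi}\jv^{l/2}e^{\tau|v|^2/4}.
\]
By \eqref{growth} with $\tau<\tau'<1$, we have $\chi_R\varphi_\tau\to\varphi_\tau$ in $\cH_l$ as $R\to\infty$. This proves density.

It now suffices to prove \eqref{coer} for $\varphi\in C_c^\infty$. Let $F^\tau=(1+e^{|v|^2/2-\alpha-\tau\varphi})^{-1}$ with $\tau\to0$. Then $\Gamma^+/\Gamma^-=e^{\tau[\varphi]}$, so $D(F^\tau)/\tau^2\to\cE(\varphi)$ by dominated convergence. Also $\lambda/\tau$ has a limit $\ell$, and $y/\tau\to\frac12\sqrt m(\varphi-\ell\cdot\xi)$ pointwise. Apply Proposition \ref{prop:relax} and Fatou's lemma.
\end{proof}

Let $\Xi$ be a polynomial orthogonal to $Null(L)$. By \eqref{coer} and the Riesz theorem there is $\Xi^*=L^{-1}\Xi\in\cH_N$, unique modulo $Null(L)$, with $\cE(\Xi^*,\psi)=\langle\Xi,\psi\rangle$ for all $\psi\in\cH_N$. Invariance under $O(3)$ gives $\langle A,B^*\rangle=0$, $\langle B,A^*\rangle=0$ and
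\begin{equation}\label{iso}
\langle A_i,A_j^*\rangle=\kappa_*\delta_{ij},\qquad
\langle B_{ij},B^*_{i'j'}\rangle=\nu_*\big(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}-\tfrac23\delta_{ij}\delta_{i'j'}\big),
\end{equation}
where $\kappa_*=\cE(A_1^*)>0$ and $\nu_*=\cE(B_{12}^*)>0$.

\section{The existence of global solutions}\label{sec3}

\subsection{Uniform estimate for velocity averages}
The next lemma is a velocity averaging estimate in the sense of \cite{GLPS}. The source term is the sum of a part bounded in $L^2$ and a part of size $\e$ in $L^1$. The Pauli bound $|f|\le1/\e$ lets us treat the second part in $L^2$ as well. Put $p_0=19/9$.

\begin{lemma}\label{lem:av}
Let $F=\mu+\e f$ be a weak solution of \eqref{BFD}, for the kernel $b$ or for a kernel $b\one_{\cK_n}$, with $\int H(F^\inn)\,\d x\le C_0\e^2$. Let $\psi\in C_c^\infty(\R^3)$, $\varrho=\int f\psi\,\d v$ and $Q=(0,T)\times\R^3$. Then
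\[
\e\|\varrho\|_{L^\infty}+\|\varrho\|_{L^\infty(0,T;L^2)}+\|\varrho\|_{L^2(0,T;H^{1/12})}+\|\varrho\|_{L^{p_0}(Q)}\le C,
\]
with $C$ independent of $\e$ and $n$.
\end{lemma}

\begin{proof}
By \eqref{ent} and Lemma \ref{lem:ent},
\begin{equation}\label{bounds}
\sup_t\int H\,\d x\lesssim\e^2,\qquad\int_0^\infty\!\!\int D\,\d x\,\d t\lesssim\e^4,\qquad\sup_t\|\jv f\|_{L^2_{x,v}}\lesssim1 .
\end{equation}
The first two bounds on $\varrho$ follow.

Let $P_\Lambda$ be the Littlewood-Paley projection in $x$ to frequencies of size $\Lambda\ge1$, and let $\tau=\Lambda^{-4/5}$. For $\varphi_0\in C_c^\infty(Q)$, put $\varphi=P_\Lambda\varphi_0$ and
\[
\Psi=\psi(v)\int_0^\tau\Big(1-\frac{t'}\tau\Big)\varphi(t-\e t',x-t'v)\,\d t',\qquad
\tilde\varphi=\frac1\tau\int_0^\tau\varphi(t-\e t',x-t'v)\,\d t'.
\]
Then $(\e\partial_t+v\cdot\nabla_x)\Psi=\psi(\varphi-\tilde\varphi)$, and $\Psi$ is supported in $0<t<T+1$. It decays rapidly in $x$, so it is an admissible test function by \eqref{bounds} and \eqref{c1}. Hence
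\[
\iint\varrho\varphi=\iiint f\psi\tilde\varphi-\frac1{\e^2}\iint C(F;\Psi).
\]
Let $(\varpi,\eta)$ be the Fourier variables of $(t,x)$. The multiplier that defines $\tilde\varphi$ is bounded by $\min(1,2/(\tau|\e\varpi+v\cdot\eta|))$. Integrating its square against $\psi^2\d v$ gives
\[
\|\psi\tilde\varphi\|_{L^2}\lesssim(\tau\Lambda)^{-1/2}\|\varphi_0\|_{L^2}.
\]
Bernstein's inequality and the embedding $H^3_v\subset C^1_v$ give
\[
\|\Psi\|_{L^2_{t,x}C^1_v}\lesssim\tau(\tau\Lambda)^3\|\varphi_0\|_{L^2},\qquad\|\Psi\|_{L^\infty_{t,x}C^1_v}\lesssim\tau(\tau\Lambda)\|\varphi_0\|_{L^\infty}.
\]
By \eqref{c1}, which also holds for $b\one_{\cK_n}$, we have $|C(F;\Psi)|\lesssim\sqrt D\,(1+\sqrt H)\|\Psi\|_{C^1_v}$. With \eqref{bounds} we obtain
\[
\Big|\iint(P_\Lambda\varrho)\,\varphi_0\Big|\lesssim(\Lambda^{-1/10}+\Lambda^{-1/5})\|\varphi_0\|_{L^2}+\Lambda^{-3/5}\,\e\|\varphi_0\|_{L^\infty}.
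\]
Let $\varphi_0\to P_\Lambda\varrho$ in $L^2(Q)$ with $\e\|\varphi_0\|_{L^\infty}\lesssim1$. This gives $\|P_\Lambda\varrho\|_{L^2(Q)}\lesssim\Lambda^{-1/10}$, and hence the $H^{1/12}$ bound. The last bound follows from the Gagliardo-Nirenberg inequality $\|\varrho\|_{L^{p_0}_x}^{p_0}\lesssim\|\varrho\|_{L^2_x}^{p_0-2}\|\varrho\|_{H^{1/12}_x}^2$.
\end{proof}

\subsection{Approximate solutions and the global existence}
We use the following compactness result \cite[Corollary 4]{Si}. On a bounded domain, a family that is bounded in $L^2(0,T;H^\beta)$, $\beta>0$, and whose time derivatives are bounded in $L^1(0,T;H^{-2})$, is precompact in $L^2_{t,x}$.

\begin{proof}[{\bf Proof of Theorem \ref{th1}}]
Fix $\e$. We approximate $b$ by $b_n=b\one_{\cK_n}$ and the data by
\[
F_n^\inn=\mu+(1-\tfrac1n)\one_{|x|\le n,\,|v|\le n}(F^\inn-\mu).
\]
By convexity, $H(F_n^\inn)\le H(F^\inn)$.

The approximate problem is solved as in \cite{Do}. Replace $F$ by $F^\sharp=\max(0,\min(F,1))$ in the collision term. This term is then globally Lipschitz on $L^\infty$, so Picard iteration along characteristics gives a global solution $F_n$. The collision term has the form $(1-F_n^\sharp)I^+-F_n^\sharp I^-$ with $0\le I^\pm\le C_n$. So $0\le F_n\le1$, and on bounded time intervals $F_n$ stays away from $0$ and $1$ for $|v|\le n$. The iteration started at $\mu$ also shows that $F_n=\mu$ if $|v|>n$ or $|x|>n+nt/\e$. We may therefore apply the chain rule to $h$ along characteristics. Since $[\partial_Fh]=\log(\Gamma^+/\Gamma^-)$, this gives \eqref{ent} with the dissipation $D_n$ of the kernel $b_n$.

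By \eqref{c1}, the integrals $\iint F_n(t)\varphi\,\d x\d v$, $\varphi\in C_c^\infty(\R^6)$, are uniformly H\"older continuous on bounded time intervals. Along a subsequence, $F_n(t)\wto F(t)$ weak-$\star$ for every $t$, and $F$ is weak-$\star$ continuous. The averages $\int(F_n-\mu)\psi_i\,\d v$ are bounded in $L^2(0,T;H^{1/12})$ by Lemma \ref{lem:av}. Their time derivatives are bounded in $L^1(0,T;H^{-2})$ by \eqref{c1}. So, along a further subsequence, they all converge a.e. This means that
\[
F_n(t,x,\cdot)\wto F(t,x,\cdot)\quad\text{weak-$\star$, for a.e. }(t,x).
\]
Lemma \ref{lem:weak}(i) gives $D(F)\le\liminf D_n(F_n)$ a.e. Fatou's lemma and the convexity of $h$ then yield \eqref{ent}.

Finally, take a test function $\varphi(t,x)\psi(v)$. The part of the collision term carried by $\cK_j$ converges a.e. and boundedly, by Lemma \ref{lem:weak}(i). By \eqref{c2}, the remaining part is $O(\sqrt{\delta_j})$ in $L^1_\loc$, uniformly in $n$, and the same is true for $F$. So $F$ satisfies the equation for such test functions. The general case follows by density and \eqref{c1}.
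\end{proof}

\section{Limit to Incompressible Navier-Stokes-Fourier Equations}\label{sec4}

We now prove Theorem \ref{th2}. Fix $T>0$ and let $Q=(0,T)\times\R^3$; a diagonal argument then covers all $T$. We pass to subsequences freely, and we write $H$ and $D$ for $H(F_\e)$ and $D(F_\e)$. Unless another space is named, $o(1)$ denotes a quantity that tends to zero in $L^1(Q)+L^2(Q)$. The bounds \eqref{bounds} hold throughout.

By \eqref{h1}, the function $X_\e=f_\e/\sqrt{m+\e|f_\e|}$ satisfies
\begin{equation}\label{X}
\tfrac12X_\e^2\le\e^{-2}h,\qquad\sup_t\|X_\e-f_\e/\sqrt m\|_{L^1(\R^3\times B_\rho)}\le C_\rho\,\e .
\end{equation}
At $t=0$ this shows that $\|g^\inn\|<\infty$ and $\mathfrak d\ge0$. Suppose that $f_\e(0)/m\to g^\inn$ strongly. Then, at $t=0$ and along subsequences, $\e^{-2}h\to\frac12m(g^\inn)^2$ a.e., and $\e^{-2}h\le f_\e^2/m$. Dominated convergence gives $\mathfrak d=0$. This is the last assertion of the theorem.

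\subsection{The limit from the entropy estimate}
Let $\cB_\e\subset Q$ be the set of $(t,x)$ at which $F_\e$ violates \eqref{good}. By Lemma \ref{lem:av} and Chebyshev's inequality,
\begin{equation}\label{bad}
|\cB_\e|\lesssim\e^{p_0}+\e^4\lesssim\e^{p_0}.
\end{equation}
Outside $\cB_\e$, let $\lambda$ and $y$ be given by Proposition \ref{prop:relax}. On $\cB_\e$, set $\lambda=0$ and $y=0$. Define
\[
\ell_\e=\frac\lambda\e,\qquad g_\e=\ell_\e\cdot\xi,\qquad w_\e=\frac{2y}{\e^2\sqrt m},\qquad q_\e=\frac{\Phi(F_\e)}{\e^2},
\]
and let $u_\e$ be the coefficient of $v$ in $g_\e$. Then $|\sqrt m\,w_\e|_N$ and $\|q_\e\|_{L^2(\cC;b)}$ are bounded in $L^2(Q)$. By \eqref{lambda} and Lemma \ref{lem:av}, $\ell_\e$ is bounded in $L^\infty_tL^2_x\cap L^{p_0}(Q)$, and $\e|\ell_\e|\le\frac14$. Hence
\begin{equation}\label{ell}
\big\|\e|\ell_\e|^2\big\|^2_{L^2(Q)}+\big\|\e|\ell_\e|^3\big\|_{L^1(Q)}+\Big\|\ell_\e-\Sigma^{-1}\!\int\chi\xi f_\e\,\d v\Big\|_{L^2(Q)}^2\lesssim\e^{p_0-2}.
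\end{equation}
For bounded $v$ we have $|f_\e-mg_\e|\lesssim\e|\ell_\e|^2+\e^{-1}(|y|+\one_{\cB_\e})$. Since $\jv f_\e$ is bounded in $L^2$, it follows that
\begin{equation}\label{fg}
f_\e-mg_\e\to0\quad\text{in }L^2(Q\times\R^3).
\end{equation}

Let $R=1+|\log\e|$. Then $R^C\e^\beta\to0$ and $\e^{-C}e^{-\beta R^2}\to0$ for all $C,\beta>0$. For a polynomial $\varphi(v)$, we introduce the truncated moment
\[
\{\varphi\}_\e=\int\chi_R\,\varphi f_\e\,\d v .
\]

\begin{lemma}[Conservation defects]\label{lem:defect}
We have $\e^{-3}C(F_\e;\chi_R\xi)=o(1)$.
\end{lemma}

\begin{proof}
Let $Y=\int\jv^k(F_\e-M)_+\d v$ and $\rho\ge1$. We use \eqref{h2} for $|v|>\rho$. For $|v|\le\rho$ we use \eqref{Fy} and Proposition \ref{prop:relax} outside $\cB_\e$, and the Pauli bound on $\cB_\e$. Thus
\[
Y\lesssim\rho^{k-2}H+\rho^{N+2}D+\rho^5\one_{\cB_\e},\qquad\text{so}\qquad\|Y\|_{L^1(Q)}\lesssim\rho^{k-2}\e^2+\rho^{N+2}\e^{p_0}.
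\]
The choice $\rho=\e^{-(p_0-2)/(N+4)}$ gives $\|Y\|_{L^1(Q)}\lesssim\e^{2+\beta}$ for some $\beta>0$. Now apply \eqref{c1}, with the integral restricted to $|v|\ge R/4$, and use $F_\e\le M+(F_\e-M)_+$:
\[
\frac{|C(F_\e;\chi_R\xi)|}{\e^3}\lesssim R^{9/2}\,\frac{\sqrt D}{\e^2}\;\frac{e^{-R^2/200}+\sqrt Y}{\e}.
\]
The first term tends to zero in $L^2(Q)$ and the second in $L^1(Q)$.
\end{proof}

\begin{lemma}[Densities and fluxes]\label{lem:flux}
We have $\{\xi\}_\e-\langle\xi,g_\e\rangle\to0$ in $L^2(Q)$, and
\begin{equation}\label{flux}
\begin{aligned}
\e^{-1}\{B\}_\e&=E_2\big(u_\e\otimes u_\e-\tfrac13|u_\e|^2I\big)+\langle B,w_\e\rangle+o(1),\\
\e^{-1}\{A\}_\e&=u_\e\big\langle\tfrac56|v|^2-K_A,g_\e\big\rangle+\langle A,w_\e\rangle+o(1).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Fy} and Taylor's formula in $\lambda$,
\[
f_\e=mg_\e+\tfrac\e2m(1-2\mu)g_\e^2+\e mw_\e+\e\mathcal R,
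\]
where
\[
|\mathcal R|\lesssim\e|\ell_\e|^3M+\e^{-2}\big(|\lambda|\sqrt M\,|y|+y^2+\one_{\cB_\e}\big).
\]
Let $Z=\int_{B_R}\jv^3|\mathcal R|\,\d v$. By \eqref{bad}, \eqref{ell} and Proposition \ref{prop:relax},
\[
\|Z\|_{L^1(Q)}\lesssim R^{N+3}\e^{p_0-2},\qquad\|Z\|_{L^\infty(Q)}\lesssim R^{N+3}\e^{-2}.
\]
So $Z\to0$ in $L^1(Q)$ and $\e Z\to0$ in $L^2(Q)$. In the other terms $\chi_R$ may be removed at a cost smaller than any power of $\e$. With \eqref{ell}, this proves the first assertion.

The term $mg_\e$ does not contribute to the fluxes, because $A$ and $B$ are orthogonal to $Null(L)$. For the quadratic term, write $g_\e=u_\e\cdot v+\bar g$ with $\bar g$ radial, and note that $m(1-2\mu)v=-\nabla_vm$. Isotropy and an integration by parts give
\begin{align*}
\tfrac12\langle B,(1-2\mu)g_\e^2\rangle&=\tfrac12\big\langle u_\e\cdot\nabla_v\big((u_\e\cdot v)B\big),1\big\rangle=E_2\big(u_\e\otimes u_\e-\tfrac13|u_\e|^2I\big),\\
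\tfrac12\langle A,(1-2\mu)g_\e^2\rangle&=\big\langle u_\e\cdot\nabla_v(\bar gA),1\big\rangle=u_\e\big\langle\tfrac56|v|^2-K_A,\bar g\big\rangle .
\end{align*}
In the last step we used $\langle\frac{|v|^2}2-K_A,|v|^2\rangle=0$.
\end{proof}

Let $c=\sqrt{2K_A/3}$ be the speed of sound. Testing \eqref{BFD} with $\chi_R\xi$ and using Lemma \ref{lem:defect}, we obtain the approximate conservation laws
\begin{equation}\label{laws}
\left\{\begin{aligned}
&\partial_t\{v\}_\e+\e^{-1}\nabla_x\{\tfrac{|v|^2}3\}_\e+\nabla_x\cdot\e^{-1}\{B\}_\e=o(1),\\
&\partial_t\{\tfrac{|v|^2}3\}_\e+c^2\e^{-1}\nabla_x\cdot\{v\}_\e+\tfrac23\nabla_x\cdot\e^{-1}\{A\}_\e=o(1),\\
&\partial_t\{\tfrac{|v|^2}2-K_A\}_\e+\nabla_x\cdot\e^{-1}\{A\}_\e=o(1).
\end{aligned}\right.
\end{equation}
The fluxes $\e^{-1}\{A\}_\e$ and $\e^{-1}\{B\}_\e$ are bounded in $L^1(Q)+L^2(Q)$. For the initial values, split the $v$-integral into $\{F^\inn_\e\le M\}$ and its complement. By \eqref{h2}, $\{\xi\}_\e(0)$ is the sum of a term that converges weakly in $L^2$ to $\langle\xi,g^\inn\rangle$ and a term that is $O(\e)$ in $L^1$.

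Let $\eta$ be the Fourier variable of $x$ and $\omega=\eta/|\eta|$. For $n=\pm1$, set
\[
e_n=\frac{\frac13|v|^2-nc\,v\cdot\omega}{c\sqrt{2E_2}},\qquad
\Xi_n=(v\cdot\omega+nc)\,e_n=\frac{\frac23A\cdot\omega-nc\,B:\omega\otimes\omega}{c\sqrt{2E_2}}.
\]
The symmetric operator $\mathbf P(v\cdot\omega)$ on $Null(L)$ has the unit eigenvectors $e_n$, with eigenvalues $-nc$. Its kernel is spanned by $\frac{|v|^2}2-K_A$ and the functions $v\cdot\omega'$ with $\omega'\perp\omega$. Define $z_\e^n$ by $\hat z_\e^n=\int\chi_Re_n\hat f_\e\,\d v$. By \eqref{laws},
\begin{equation}\label{wave}
\partial_t\hat z_\e^n-\frac{inc|\eta|}\e\hat z_\e^n+\frac{i|\eta|}\e\int\chi_R\,\Xi_n\hat f_\e\,\d v=\text{error},
\end{equation}
where the error is a linear combination of Fourier transforms of $o(1)$ terms, with coefficients smooth in $\omega$.

\medskip\noindent{\bf Strong convergence.}
Let $S_\Lambda$ be the Fourier multiplier $\chi(\eta/\Lambda)$. It maps $L^1+L^2$ into every $H^l$. By Lemma \ref{lem:flux}, \eqref{ell} and Lemma \ref{lem:av},
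\begin{equation}\label{high}
\lim_{\Lambda\to\infty}\limsup_{\e\to0}\|(I-S_\Lambda)\{\xi\}_\e\|_{L^2(Q)}=0 .
\end{equation}
By \eqref{laws}, the time derivatives of $S_\Lambda\mathcal P\{v\}_\e$ and $S_\Lambda\{\frac{|v|^2}2-K_A\}_\e$ are bounded in $L^1(0,T;L^2)$. So these two families are precompact in $L^2_\loc([0,T]\times\R^3)$.

The acoustic part disperses, as in \cite{DG}. If $\hat\varphi$ is supported in $B_\Lambda$, then polar coordinates and Plancherel's theorem in $t$ give
\[
\sup_x\int_\R\big|e^{\pm ict|D_x|/\e}\varphi(x)\big|^2\d t\lesssim\e\Lambda^2\|\varphi\|^2 .
\]
After multiplication by $\chi(\eta/\Lambda)$, equation \eqref{wave} has data bounded in $L^2$ and a source bounded in $L^1(0,T;L^2)$. By Duhamel's formula, $S_\Lambda z_\e^n\to0$ in $L^\infty_xL^2_t$. The same holds after applying any bounded Fourier multiplier. Hence $S_\Lambda\{|v|^2\}_\e$ and $S_\Lambda(I-\mathcal P)\{v\}_\e$ tend to zero in $L^2_\loc$.

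By \eqref{high} and Lemma \ref{lem:flux}, $\ell_\e$ converges strongly in $L^2_\loc([0,T]\times\R^3)$. The limit $g$ of $g_\e$ satisfies $\langle|v|^2,g\rangle=0$ and $\nabla_x\cdot\langle v,g\rangle=0$. Thus
\[
g=u\cdot v+\theta\big(\tfrac{|v|^2}2-K_A\big),\qquad\nabla_x\cdot u=0,\qquad u,\theta\in L^\infty_tL^2_x .
\]
Now \eqref{fg} gives \eqref{conv} in $L^2_\loc(L^2(\d v))$. By \eqref{h2},
\[
\int_{|v|>\rho}\jv^2|f_\e|\,\d v\lesssim e^{-\rho^2/10}\,\frac{\sqrt H}\e+\frac H\e ,
\]
which gives the convergence in $L^1_\loc(L^1(\jv^2\d v))$.

\subsection{The limiting equations}
To prove \eqref{Leray} we must also follow the acoustic waves. We do so by the filtering method \cite{Sc}. Let $\cU=e^{-ict|D_x|/\e}$. For $n\in\{0,\pm1\}$, take weak limits
\[
\cU^ng_\e\wto g^{(n)},\qquad\cU^nw_\e\wto w^{(n)},\qquad\cU^nq_\e\wto q^{(n)}
\]
in the $L^2$ spaces in which these families are bounded. In particular, $g^{(0)}=g$.

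We use test functions $\varphi(t,x)$ with $\hat\varphi\in C_c^\infty([0,T)\times(\R^3\setminus\{0\}))$. They are dense in $L^2(Q)$, and $\cU^n\varphi$ is bounded in $L^2(Q)\cap L^\infty(Q)$. So $o(1)$ terms do not contribute to any of the three limits. For $n=\pm1$, the dispersive estimate for the wave equation also gives
\begin{equation}\label{disp}
\|\cU^n\varphi(t)\|_{L^\infty_x}\le C_\varphi\,\e/t .
\end{equation}

Outside $\cB_\e$, \eqref{Phiy} shows that on $\cK_j$
\[
\big|q_\e-\tfrac12\sqrt\cN\,[w_\e]\big|\le C_j\,\e^{-2}\sum_i\big(|\lambda||y(v^i)|+y(v^i)^2\big).
\]
The right side is $O(\e)$ in $L^1(Q\times\cK_j)$. The norm of $q_\e\one_{\cB_\e}$ in that space is $O(|\cB_\e|^{1/2})$. Hence
\begin{equation}\label{q}
q^{(n)}=\tfrac12\sqrt\cN\,[w^{(n)}],\qquad w^{(n)}\in L^2(Q;\cH_N),\qquad\int_\cC b\,|q^{(n)}|^2=\cE(w^{(n)}).
\end{equation}
For $\psi\in C_c^\infty(\R^3)$, \eqref{BFD} and \eqref{c3} give
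\[
\e\,\partial_t\int f_\e\psi\,\d v+\nabla_x\cdot\int vf_\e\psi\,\d v=-\frac12\int_\cC b\sqrt\cN\,q_\e[\psi]+o(1).
\]
Apply $\cU^n$ and pass to the limit, using \eqref{fg} and \eqref{q}. For a.e. $(t,\eta)$ we obtain
\begin{equation}\label{corr}
i\big\langle(nc|\eta|+v\cdot\eta)\,\hat g^{(n)},\psi\big\rangle=-\cE(\hat w^{(n)},\psi).
\end{equation}
By the density statement of Proposition \ref{prop:L}, this holds for all $\psi\in\cH_N$.

Take $n=0$. Since $\eta\cdot\hat u=0$, we have $(v\cdot\eta)\hat g=B:\eta\otimes\hat u+A\cdot\eta\,\hat\theta$. So, modulo $Null(L)$,
\[
\hat w^{(0)}=-i\big(B^*:\eta\otimes\hat u+A^*\cdot\eta\,\hat\theta\big).
\]
By \eqref{iso},
\begin{gather}
\int\cE(w^{(0)})\,\d x=\nu_*\|\nabla_xu\|^2+\kappa_*\|\nabla_x\theta\|^2,\label{diss}\\
\langle B,w^{(0)}\rangle=-\nu_*\big(\nabla_xu+(\nabla_xu)^T\big),\qquad\langle A,w^{(0)}\rangle=-\kappa_*\nabla_x\theta .\notag
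\end{gather}
In particular, $u,\theta\in L^2(0,T;H^1)$.

The quadratic terms in \eqref{flux} converge in $L^1_\loc$ to $E_2(u\otimes u-\frac13|u|^2I)$ and $C_Au\theta$. Test the first equation of \eqref{laws} with a divergence-free field in $C_c^\infty([0,T)\times\R^3)$, and the third with a scalar function in the same class. In the limit we obtain the weak formulation of \eqref{NSF} with data $(u^\inn,\theta^\inn)$. As usual, it follows that $u$ and $\theta$ have representatives in $C_w([0,T];L^2)$.

\subsection{The energy inequality}
We show that the acoustic waves and the initial layer account for all of their own initial entropy. For the classical equation, these two effects were included in the relative entropy method by Saint-Raymond \cite{SR}. Here we work with weak limits, and no strong solution is needed.

\medskip\noindent{\bf The acoustic waves.}
Let $n=\pm1$. Taking $\psi\in Null(L)$ in \eqref{corr} shows that $\hat g^{(n)}=\hat z^ne_n$ for a scalar function $z^n$. By Lemma \ref{lem:flux}, $z^n$ is the limit of $\cU^nz_\e^n$. Then \eqref{corr} gives $\hat w^{(n)}=-i|\eta|\hat z^n\,\Xi_n^*$ modulo $Null(L)$.

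Multiply \eqref{wave} by $e^{-inct|\eta|/\e}$ and insert \eqref{flux}. The quadratic terms are bounded in $L^\infty_tL^1_x$, so they vanish in the limit by \eqref{disp} and dominated convergence in $t$. We get
\[
\partial_t\hat z^n=-i|\eta|\langle\Xi_n,\hat w^{(n)}\rangle=-|\eta|^2\cE(\Xi_n^*)\,\hat z^n,\qquad\hat z^n(0)=\langle e_n,\hat g^\inn\rangle .
\]
Since $\cE(\hat w^{(n)})=|\eta|^2\cE(\Xi_n^*)|\hat z^n|^2$, this yields
\begin{equation}\label{acoustic}
\frac12\|g^{(n)}(t)\|^2+\int_0^t\!\!\int\cE(w^{(n)})\,\d x\,\d t'=\frac12\|z^n(0)\|^2 .
\end{equation}
The spectral decomposition of $\mathbf P(v\cdot\omega)$ also gives
\begin{equation}\label{split}
\|\mathbf Pg^\inn\|^2=E_2\|u^\inn\|^2+C_A\|\theta^\inn\|^2+\|z^1(0)\|^2+\|z^{-1}(0)\|^2 .
\end{equation}

\medskip\noindent{\bf The initial layer.}
Let $\check F_\e(\tau)=F_\e(\e^2\tau)=\mu+\e\check f_\e$ and $\check q_\e=\Phi(\check F_\e)/\e$. By \eqref{bounds} and \eqref{X}, we may assume that $\check f_\e\wto m\check g$ with $\check g\in L^\infty_\tau L^2(m\,\d v\,\d x)$. We may also assume that $\check q_\e\wto\check q$ in $L^2((0,\infty)\times\R^3;L^2(\cC;b))$. By \eqref{Phi0}, $\check q=\frac12\sqrt\cN[\check g]$.

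The equation reads $\partial_\tau\check f_\e+\e v\cdot\nabla_x\check f_\e=\e^{-1}C(\check F_\e)$. By \eqref{c3}, its limit is
\[
\partial_\tau\langle\check g,\psi\rangle+\cE(\check g,\psi)=0,\qquad\check g(0)=g^\inn .
\]
For a.e. $x$ we have $\check g\in L^2_\loc([0,\infty);\cH_0)$, and the equation holds for all $\psi\in\cH_0$ by Proposition \ref{prop:L}. Such variational solutions are unique. So $\check g=e^{-\tau L}g^\inn$, where $L$ is the self-adjoint operator on $L^2(m\,\d v)$ associated with the closed form $(\cE,\cH_0)$. Its kernel is $Null(L)$. Weak lower semicontinuity and the spectral theorem give, for every $\delta>0$,
\begin{equation}\label{layer}
\liminf_{\e\to0}\frac1{\e^4}\int_0^\delta\!\!\int D\,\d x\,\d t\ge\int_0^\infty\!\!\int\cE(\check g)\,\d x\,\d\tau=\frac12\|(\mathbf I-\mathbf P)g^\inn\|^2 .
\end{equation}

\medskip\noindent{\bf The temperature.}
We renormalize the temperature equation as in \cite{DL}. Let a subscript $\delta$ denote mollification in $x$. Since $u$ and $\nabla_x\theta$ lie in $L^2(Q)$,
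\[
\partial_t\theta_\delta+u\cdot\nabla_x\theta_\delta-\frac{\kappa_*}{C_A}\Delta_x\theta_\delta=u\cdot\nabla_x\theta_\delta-(u\cdot\nabla_x\theta)_\delta\to0\quad\text{in }L^1(Q).
\]
Take $\beta$ with $\beta(0)=\beta'(0)=0$ and $\beta''\in C_c^\infty(\R;[0,1])$. Multiply by the bounded function $\beta'(\theta_\delta)$, integrate, and let $\delta\to0$. For every $t$,
\[
C_A\int\beta(\theta(t))\,\d x+\kappa_*\int_0^t\!\!\int\beta''(\theta)|\nabla_x\theta|^2\,\d x\,\d t'=C_A\int\beta(\theta^\inn)\,\d x .
\]
Letting $\beta''\uparrow1$ proves \eqref{temp}.

\medskip\noindent{\bf Conclusion.}
Let $I\subset(0,T)$ be an interval. By the Riemann-Lebesgue lemma in $t$, the operators $\cU^{\pm1}$ and $\cU^{\pm2}$ tend weakly to zero on Hilbert-valued $L^2(I\times\R^3)$. Suppose that $Y_\e$ is bounded in such a space and that $\cU^nY_\e\wto Y^{(n)}$. Expanding the square of the norm of $Y_\e-\sum_n\cU^{-n}Y^{(n)}$ gives
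\[
\liminf_{\e\to0}\|Y_\e\|_{L^2}^2\ge\sum_{n=0,\pm1}\|Y^{(n)}\|_{L^2}^2 .
\]
Let $0<\delta<t<T-\delta$. We apply this inequality to $q_\e$ on $(\delta,t)$ and to $X_\e$ on $(t,t+\delta)$. By \eqref{X} and \eqref{fg}, $\cU^nX_\e\wto\sqrt m\,g^{(n)}$. Average \eqref{ent} over the final time in $(t,t+\delta)$, divide by $\e^2$, and use \eqref{q} and \eqref{layer}. Then let $\delta\to0$. For a.e. $t$ we obtain
\[
\sum_{n=0,\pm1}\Big(\frac12\|g^{(n)}(t)\|^2+\int_0^t\!\!\int\cE(w^{(n)})\,\d x\,\d t'\Big)+\frac12\|(\mathbf I-\mathbf P)g^\inn\|^2\le\frac12\|g^\inn\|^2+\mathfrak d .
\]
Here $\|g^{(0)}\|^2=E_2\|u\|^2+C_A\|\theta\|^2$. Insert \eqref{diss} and \eqref{split}, and subtract \eqref{acoustic} and \eqref{temp}. What remains is \eqref{Leray} for a.e. $t$. By weak continuity it holds for every $t$. Finally, \eqref{Leray} and \eqref{temp} give $u,\theta\in L^2(0,\infty;\dot H^1)$. This completes the proof of Theorem \ref{th2}.\qed

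\begin{thebibliography}{99}
\bibitem{Al} R. Alexandre, On some related non homogeneous 3D Boltzmann models in the non cutoff case, {\em J. Math. Kyoto Univ.} {\bf 40} (2000), 493--524.

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, {\em Arch. Ration. Mech. Anal.} {\bf 152} (2000), 327--355.

\bibitem{All} T. Allemand, The incompressible Euler limit of the Boltzmann equation for a gas of fermions, arXiv:1006.4048.

\bibitem{Ar} D. Ars\'enio, From Boltzmann's equation to the incompressible Navier-Stokes-Fourier system with long-range interactions, {\em Arch. Ration. Mech. Anal.} {\bf 206} (2012), 367--488.

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II, {\em Comm. Pure Appl. Math.} {\bf 46} (1993), 667--753.

\bibitem{CGT} K. Carrapatoso, I. Gallagher and I. Tristani, The Navier-Stokes limit of kinetic equations for low regularity data, arXiv:2503.12046.

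\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, {\it The mathematical theory of dilute gases}, Springer, New York, 1994.

\bibitem{DG} B. Desjardins and E. Grenier, Low Mach number limit of viscous compressible flows in the whole space, {\em Proc. R. Soc. Lond. A} {\bf 455} (1999), 2271--2279.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, {\em Invent. Math.} {\bf 98} (1989), 511--547.

\bibitem{Do} J. Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi-Dirac particles, {\em Arch. Ration. Mech. Anal.} {\bf 127} (1994), 101--131.

\bibitem{GeL} P. Gervais and B. Lods, Hydrodynamic limits for kinetic equations preserving mass, momentum and energy: a spectral and unified approach in the presence of a spectral gap, arXiv:2304.11698.

\bibitem{GoL} F. Golse and C. D. Levermore, Stokes-Fourier and acoustic limits for the Boltzmann equation: convergence proofs, {\em Comm. Pure Appl. Math.} {\bf 55} (2002), 336--393.

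\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, {\em J. Funct. Anal.} {\bf 76} (1988), 110--125.

\bibitem{GS1} F. Golse and L. Saint-Raymond, The Navier-Stokes limit of the Boltzmann equation for bounded collision kernels, {\em Invent. Math.} {\bf 155} (2004), 81--161.

\bibitem{GS2} F. Golse and L. Saint-Raymond, The incompressible Navier-Stokes limit of the Boltzmann equation for hard cutoff potentials, {\em J. Math. Pures Appl.} {\bf 91} (2009), 508--552.

\bibitem{JWZ} N. Jiang, C. Wang and K. Zhou, The incompressible Navier-Stokes-Fourier limits from Boltzmann-Fermi-Dirac equation for low regularity data, arXiv:2509.21030.

\bibitem{JXZ} N. Jiang, L. Xiong and K. Zhou, The incompressible Navier-Stokes-Fourier limit from Boltzmann-Fermi-Dirac equation, {\em J. Differential Equations} {\bf 308} (2022), 77--129; arXiv:2102.02656.

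\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, {\em Acta Math.} {\bf 63} (1934), 193--248.

\bibitem{LM} C. D. Levermore and N. Masmoudi, From the Boltzmann equation to an incompressible Navier-Stokes-Fourier system, {\em Arch. Ration. Mech. Anal.} {\bf 196} (2010), 753--809.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, III, {\em J. Math. Kyoto Univ.} {\bf 34} (1994), 391--427, 429--461, 539--584.

\bibitem{Lu} X. Lu, On the Boltzmann equation for Fermi-Dirac particles with very soft potentials: global existence of weak solutions, {\em J. Differential Equations} {\bf 245} (2008), 1705--1761.

\bibitem{SR} L. Saint-Raymond, Hydrodynamic limits: some improvements of the relative entropy method, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 26} (2009), 705--744.

\bibitem{Sa} P. Sampaio, Hydrodynamic limits for the Boltzmann-Fermi-Dirac equation: Acoustic and Stokes-Fourier, arXiv:2609.30231.

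\bibitem{Sc} S. Schochet, Fast singular limits of hyperbolic PDEs, {\em J. Differential Equations} {\bf 114} (1994), 476--512.

\bibitem{Si} J. Simon, Compact sets in the space $L^p(0,T;B)$, {\em Ann. Mat. Pura Appl.} {\bf 146} (1987), 65--96.

\bibitem{Vi} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, {\em Arch. Ration. Mech. Anal.} {\bf 143} (1998), 273--307.

\bibitem{Za} T. Zakrevskiy, {\it Kinetic models in the near-equilibrium regime}, Ph.D. thesis, \'Ecole Polytechnique, 2015.
\end{thebibliography}
\end{document}
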